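\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

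\title{\textbf{\Large Exponential mixing and loss of memory\\ for fluid flows on rough paths}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Crisan, Holm, Leahy and Nilssen formulated fluid dynamics on geometric rough paths in order to admit subgrid-scale transport with memory. We determine what such transport does over long times. Consider a smooth incompressible drift perturbed by fractional Brownian transport noise of any Hurst index $H\in(\frac14,1)$ and any amplitude. Under a bracket condition, we prove that the rough flow has a positive Lyapunov exponent and almost surely mixes all advected scalars exponentially fast. On the torus the rate is uniform in the molecular diffusivity. We also prove that the memory is lost on large scales: for mean-zero fields and every $H$, fluid parcels converge under diffusive scaling to a non-degenerate Brownian motion. These results follow from a general mixing criterion, based on a $C^1$-stable spectral gap in $L^2$. The criterion does not use the Markov property, and it asks for regularity of the flow only on some of the time intervals. As a second application, we prove Lagrangian chaos and exponential mixing for stationary Markov weak solutions of the three-dimensional Navier--Stokes equations with non-degenerate stochastic forcing. This was previously known only with hyperviscosity.
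\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper asks how a fluid is stirred when the noise driving its Lagrangian trajectories has memory. In stochastic advection by Lie transport \cite{Holm}, the unresolved motion is modelled by a velocity that is white in time. Crisan, Holm, Leahy and Nilssen \cite{CHLN} replaced Brownian motion by a geometric rough path $\bZ$, so that fluid parcels obey
\begin{equation}\label{eq:flow}
\rmd\eta_t=u_t(\eta_t)\,\rmd t+\sum_{k=1}^K\xi_k(\eta_t)\,\rmd\bZ^k_t,\qquad \eta_0=\id .
\end{equation}
A principal motivation was to allow non-Markovian parametrizations, with fractional Brownian motion (fBm) as the model case. They showed that the variational structure of ideal fluids survives this change. It remained to find out whether such a parametrization mixes, how quickly it does so, and whether its memory reaches the resolved scales.

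For Markovian velocities these questions are well understood. Brownian flows have positive Lyapunov exponents \cite{Bax}, mix exponentially and obey a central limit theorem \cite{DKK}; see also \cite{GY,LTZ}. Small-scale Brownian transport noise converges to an eddy diffusion \cite{Gal}. Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS1,BBPS2,BBPS3} proved Lagrangian chaos and exponential mixing, uniformly in the diffusivity, for the stochastic Navier--Stokes equations in two dimensions and for the \emph{hyperviscous} equations in three. Cooperman and Rowan \cite{CR} treated degenerate forcing in two dimensions. DeWitt and Dolgopyat \cite{DD} proved a stable spectral gap on Sobolev spaces for independent, identically distributed diffeomorphisms that are coexpanding on average. Recent work on the effects of transport noise, such as \cite{Agr,GGM,DHM}, also assumes a white or Markovian velocity.

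Much less is known for fBm with $H\neq\frac12$. The ergodic theory of \cite{Hai,HP} concerns a single trajectory, and the rate of convergence in \cite{Hai} is algebraic. We know of no earlier proof of exponential mixing for these flows. Numerical experiments of Cifani and Flandoli \cite{CF} on a related model suggest that a complex spatial structure erases the memory of the noise. The usual route to mixing, through Harris' theorem for the two-point motion, needs a Markov process that forgets its past exponentially fast. It also needs moment bounds on the Lipschitz norm of the velocity, and this excludes the three-dimensional Navier--Stokes equations, whose weak solutions may be singular.

We remove both requirements in two steps. First we show that a suitable finite set of volume-preserving diffeomorphisms, which we call a \emph{template}, has a spectral gap on Hilbert--Schmidt operators on $L^2$, and that the gap survives $C^1$ perturbations. Every measure-preserving map acts isometrically on that space. Whatever the flow does between two visits to the template therefore cannot undo the contraction. Second, we find an \emph{environment} conditionally on which successive time intervals are independent and the template is visited with positive frequency. For fBm the environment is a Gaussian process that carries all of the memory. For the Navier--Stokes equations it is the sequence of velocities at integer times.

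Several ingredients have a history. Norms of averaged unitary representations were used to prove positivity of Lyapunov exponents by Furstenberg \cite{Fur} and Virtser \cite{Vir}, and by Goldsheid \cite{Gol} for non-stationary products. The passage from almost invariant Hilbert--Schmidt operators to invariant states comes from Bekka's theory of amenable representations \cite{Bek}. Pseudodifferential operators were used to obtain a gap for random diffeomorphisms in \cite{DD}, which is the closest precedent for Theorem \ref{thm:gap}. For Brownian noise on the torus, an $\ell^2$ contraction of the mean energy spectrum appears in \cite{LTZ}. Conditioning on all but a set of local choices is in the spirit of Gou\"ezel's pivoting method \cite{Gou}.

\paragraph{The contents of this paper.}
\begin{itemize}
\item Section \ref{sec:criterion} states the spectral gap (Theorem \ref{thm:gap}) and the mixing criterion (Theorem \ref{thm:criterion}).
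\item Section \ref{sec:applications} states the results for fractional rough paths (Theorems \ref{thm:fbm} and \ref{thm:clt}) and for the Navier--Stokes equations (Theorem \ref{thm:NS}).
\item Section \ref{sec:examples} gives explicit noise fields and derives the eddy-diffusion limit.
\item Section \ref{sec:proofs} proves the main results.
\end{itemize}
Appendix \ref{app:background} lists the standard facts that we use, and Appendix \ref{app:aux} proves three auxiliary lemmas.

\paragraph{Contributions of this paper.}
To our knowledge, the following results are new.
\begin{itemize}
\item Fractional transport noise of any amplitude and any $H\in(\frac14,1)$ produces Lagrangian chaos, exponential mixing, and a dissipation time that is logarithmic in the diffusivity.
\item On large scales, mean-zero fractional transport noise acts as an ordinary diffusion, whatever the value of $H$.
\item The stochastic Navier--Stokes equations in three dimensions produce Lagrangian chaos and exponential mixing at every viscosity, whether or not their solutions stay regular.
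\end{itemize}

\paragraph{Open problems.}
\begin{itemize}
\item In Theorems \ref{thm:fbm} and \ref{thm:clt} the drift is prescribed. We do not treat the rough Euler equations of \cite{CHLN}, in which $u$ responds to $\bZ$; see Remark \ref{rem:past}.
\item The gap is obtained by compactness, so we have no explicit rates. Their dependence on $H$ and on the viscosity is unknown.
\item Theorem \ref{thm:NS} requires all Fourier modes to be forced.
\end{itemize}

\section{A mixing criterion for random flows with memory}\label{sec:criterion}

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$, with normalized volume $\mu$. Let $L^2_0$ be the space of complex square-integrable functions of mean zero. Sobolev spaces $H^s$ of scalars also consist of mean-zero functions and are normed by means of $(1-\Delta)^{s/2}$. Fix a metric for the $C^1$ topology on the group of volume-preserving $C^1$ diffeomorphisms, and let $\cO_r(g)$ be the open ball of radius $r$ about $g$.

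A map $\varphi$ in this group acts on the unit cosphere bundle $S^*M$ by
\[
\hat\varphi(x,\zeta)=\Big(\varphi(x),\frac{D\varphi(x)^{-T}\zeta}{|D\varphi(x)^{-T}\zeta|}\Big),
\qquad\text{with Jacobian}\quad J_\varphi(x,\zeta)=|D\varphi(x)^{-T}\zeta|^{-d}.
\]
We give $S^*M$ its normalized volume and write $U_\varphi f=f\circ\varphi^{-1}$. There are three associated unitary representations:
\begin{align*}
\pi_1(\varphi)f&=U_\varphi f, && f\in L^2_0,\\
\pi_2(\varphi)T&=U_\varphi TU_\varphi^*, && T\text{ a Hilbert--Schmidt operator on }L^2_0,\\
\pi_3(\varphi)w&=(J_\varphi^{-1/2}w)\circ\hat\varphi^{-1}, && w\in L^2(S^*M).
\end{align*}
The first two make sense for every invertible measure-preserving map.

\begin{definition}
A group $\Gamma$ of smooth volume-preserving diffeomorphisms is \emph{admissible} if it preserves no probability measure on $S^*M$ and no non-zero finite-dimensional subspace of $L^2_0$.
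\end{definition}

\begin{definition}
A \emph{template} is a finite set $F\ni\id$ of smooth volume-preserving diffeomorphisms, together with numbers $r,\delta\in(0,1]$, such that the following holds. For every choice of maps $\varphi_g\in\cO_r(g)$, $g\in F$, every $i\in\{1,2,3\}$ and every vector $v$,
\begin{equation}\label{eq:template}
\max_{g\in F}\|\pi_i(\varphi_g)v-\pi_i(\varphi_{\id})v\|\ge\delta\|v\|.
\end{equation}
\end{definition}

This property persists when $F$ is enlarged or $r$ and $\delta$ are decreased.

\begin{theorem}[Stable spectral gap]\label{thm:gap}
Every admissible group contains a template.
\end{theorem}
\begin{proof}
See Section \ref{proof:gap}.
\end{proof}

Now let $\eta_t$, $t\ge0$, be random invertible measure-preserving maps with $\eta_0=\id$. Write $\eta_t=\eta_{t,n}\circ\eta_n$ for $t\in[n,n+1]$. We call the family $(\eta_{t,n})_{t\in[n,n+1]}$ the $n$th \emph{block}, and put $\varphi_n=\eta_{n+1,n}$.

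\begin{assumption}\label{asm:env}
There are a $\sigma$-field $\cG$ (the \emph{environment}), a template $(F,r,\delta)$, a number $p>0$ and events $E_n\in\cG$ such that:
\begin{enumerate}[(i)]
\item the blocks are conditionally independent given $\cG$;
\item on $E_n$ we have $\Prob(\varphi_n\in\cO_r(g)\mid\cG)\ge p$ for every $g\in F$;
\item the counts $N_n=\sum_{j<n}\mathbf 1_{E_j}$ satisfy $N_n/n\to q$ almost surely, for a constant $q>0$;
\item there are $\beta\in(0,1]$ and random variables $L_n\ge1$ with $\sup_n\E L_n<\infty$ such that
\[
\|\dist(\eta_t,\eta_{t'})\|_{L^2(\mu)}\le L_n|t-t'|^\beta\qquad\text{for }t,t'\in[n,n+1].
\]
\end{enumerate}
\end{assumption}

To model molecular diffusion, we let the flow depend on an auxiliary Brownian motion $B$, which is independent of $\cG$ and of all other randomness. We write $\E^B$ for the average over $B$ alone.

\begin{theorem}[Mixing criterion]\label{thm:criterion}
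Let Assumption \ref{asm:env} hold, and put $c=\delta^2p^2/4$.
\begin{enumerate}[(i)]
\item For $i=1,2$ we have $\|\E[\pi_i(\varphi_n)\mid\cG]\|\le1-c\mathbf 1_{E_n}$. For $f,f'\in L^2_0$,
\begin{equation}\label{eq:meansquare}
\E\big[|\langle U_{\eta_t}f,f'\rangle|^2\mid\cG\big]\le(1-c)^{N_{\lfloor t\rfloor}}\|f\|_{L^2}^2\|f'\|_{L^2}^2 .
\end{equation}
\item Let $S_t=\E^BU_{\eta_t}$. For every $s>0$ there are $\gamma>0$ and an almost surely finite $D$ such that
\[
\|S_t\|_{H^s\to H^{-s}}\le De^{-\gamma t}\qquad\text{for all }t\ge0 .
\]
The rate $\gamma$ and the tail of $D$ are controlled by $M,s,\beta,c$, the law of $(N_n)$ and $\sup_n\E L_n$.
\item Suppose that each $\varphi_n$ comes with a measurable field of linear maps $A_{(n)}(x):T_xM\to T_{\varphi_n(x)}M$ of determinant $\pm1$. Suppose that Assumption \ref{asm:env}(i) holds for the pairs $(\varphi_n,A_{(n)})$, and that (ii) holds for the events $\{\varphi_n\in\cO_r(g),\ A_{(n)}=D\varphi_n\}$. Let $A_n(x)$ be the product of these linear maps along the first $n$ steps of the orbit of $x$. Then there is a constant $\lambda>0$ such that, almost surely,
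\[
\liminf_{n\to\infty}n^{-1}\log|A_n(x)|\ge\lambda\qquad\text{for a.e.\ }x .
\]
\end{enumerate}
\end{theorem}
\begin{proof}
See Section \ref{proof:criterion}.
\end{proof}

\begin{remark}\label{rem:past}
The environment may have arbitrarily long memory, and outside the events in Assumption \ref{asm:env}(ii) the maps need not even be continuous. Conditional independence, however, cannot be replaced by non-degeneracy given the past. If $\varphi_{2n+1}=\varphi_{2n}^{-1}$, then each even block may have full support given the past, and yet nothing mixes.
\end{remark}

\section{Applications of the criterion to fluid flows}\label{sec:applications}

When $M=\T^d=\R^d/(2\pi\mathbb Z)^d$, we add the term $\sqrt{2\kappa}\,\rmd B_t$ to the equation for the trajectories, where $\kappa\in[0,1]$. On other manifolds we take $\kappa=0$. In both cases
\[
\theta_t=\E^B[\theta_0\circ\eta_t^{-1}]
\]
is the advected scalar with diffusivity $\kappa$ (Appendix \ref{app:advection}). For $\kappa=0$, let $A_t(x)$ be the linearization of the flow along the trajectory of $x$. It equals $D\eta_t(x)$ when the flow is smooth.

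\begin{definition}\label{def:mixing}
A random flow is \emph{exponentially mixing and chaotic} if the following hold.
\begin{enumerate}[(a)]
\item For every $s>0$ there are $\gamma>0$, independent of $\kappa$, and a tight family of random variables $(D_\kappa)$ such that, almost surely,
\[
\|\theta_t\|_{H^{-s}}\le D_\kappa e^{-\gamma t}\|\theta_0\|_{H^s}\qquad\text{for all }t\ge0\text{ and }\theta_0\in H^s .
\]
\item There is a constant $\lambda>0$ such that, almost surely, $\liminf_{t\to\infty}t^{-1}\log|A_t(x)|\ge\lambda$ for a.e.\ $x$.
\item There are $\gamma'>0$ and a tight family $(D'_\kappa)_{\kappa>0}$ such that, almost surely,
\[
\|\theta_t\|_{L^2}\le D'_\kappa\,\kappa^{-1/4}e^{-\gamma' t}\|\theta_0\|_{H^1}\qquad\text{for all }t\ge0\text{ and }\theta_0\in H^1 .
\]
\end{enumerate}
\end{definition}

\subsection{Mixing on fractional rough paths}

Let $\bZ$ be the canonical geometric lift of a $K$-dimensional fBm $Z$ with Hurst index $H\in(\frac14,1)$. Let $\xi_1,\dots,\xi_K$ be smooth divergence-free vector fields, and let $\mathfrak g'$ be the span of their iterated Lie brackets of length at least two.

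\begin{assumption}\label{asm:bracket}
\leavevmode
\begin{enumerate}[(i)]
\item For all $x\ne y$, $\{(Y(x),Y(y)):Y\in\mathfrak g'\}=T_xM\times T_yM$.
\item For all $x$, $\{DY(x):Y\in\mathfrak g',\ Y(x)=0\}=\mathfrak{sl}(T_xM)$.
\end{enumerate}
\end{assumption}

The assumption is unaffected by multiplying the $\xi_k$ by a non-zero constant, so it places no restriction on the amplitude of the noise.

\begin{theorem}[Exponential mixing with memory]\label{thm:fbm}
Let $H\in(\frac14,1)$ and let Assumption \ref{asm:bracket} hold. Let $u$ be a deterministic divergence-free field which, for every $m$, is a bounded continuous function of time with values in $C^m$. Then the flow \eqref{eq:flow} is exponentially mixing and chaotic.
\end{theorem}
\begin{proof}
See Section \ref{proof:fbm}.
\end{proof}

\subsection{Loss of memory on large scales}

Let $M=\T^d$ and $\kappa=0$, and let $\tilde\eta_t$ be the lift of the flow to $\R^d$. A spatially constant noise field would move every parcel a distance of order $t^H$. Fields of mean zero behave differently. Put
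\[
\mathsf X^L_t(x)=L^{-1}\big(\tilde\eta_{L^2t}(x)-x\big).
\]

\begin{theorem}[Brownian limit for every Hurst index]\label{thm:clt}
In the setting of Theorem \ref{thm:fbm}, suppose that $u$ is independent of time and that $u,\xi_1,\dots,\xi_K$ have mean zero. Then there is a deterministic positive definite matrix $\mathsf D$ such that, for every bounded continuous function $\Psi$ on $C([0,\infty);\R^d)$,
\[
\int_{\T^d}\Psi\big(\mathsf X^L(x)\big)\,\rmd\mu(x)\longrightarrow\E\,\Psi(\mathsf W)\qquad\text{in }L^2(\Prob)\text{ as }L\to\infty .
\]
Here $\mathsf W$ is a Brownian motion with covariance $2\mathsf Dt$.
\end{theorem}
\begin{proof}
See Section \ref{proof:clt}.
\end{proof}

The integral on the left is taken in a single realization of the noise. The limit therefore describes the spreading of a cloud of parcels within one flow.

\subsection{The three-dimensional Navier--Stokes equations}

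On $\T^3$, consider
\begin{equation}\label{eq:NS}
\rmd u+b(u,u)\,\rmd t=\nu\Delta u\,\rmd t+Q\,\rmd W,\qquad Q=\varepsilon(-\Delta)^{-a/2},\qquad a>\tfrac72 .
\end{equation}
Here $\nu,\varepsilon>0$ are arbitrary, $b(v,w)$ is the Leray projection of $v\cdot\nabla w$, and $W$ is a cylindrical Wiener process on the mean-zero divergence-free fields in $L^2$. Let $V$ be the space of such fields in $H^{a-1}$, so that $V\subset C^1$. Data in $V$ have a unique local strong solution.

\begin{definition}\label{def:markov}
A \emph{stationary Markov solution} is a weak martingale solution of \eqref{eq:NS}, with paths weakly continuous in $L^2$ and locally square integrable in $H^1$, such that:
\begin{enumerate}[(S1)]
\item it is a stationary Markov process, ergodic under the unit time shift, and $\E\|u_0\|_{H^1}^2<\infty$;
\item the law of $u_0$ is carried by $V$ and charges every ball of $V$ about the origin;
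\item up to the exit time from any ball of $V$, it has the same law as the local strong solution.
\end{enumerate}
\end{definition}

Such solutions exist. Flandoli and Romito \cite{FR} constructed Markov selections and proved weak--strong uniqueness and full support in $V$. Romito \cite{Rom} proved that each selection has a unique invariant measure, which is mixing. (In their notation $a=\frac32+2\alpha_0$ and $V=\mathcal W$.) Our proof uses only (S1)--(S3). Since $u\in L^2_{\rm loc}H^1$, the trajectories are given by the DiPerna--Lions flow \cite{DL}, and $A_t$ solves $\dot A=\nabla u_t(\eta_t)A$ with $A_0=I$.

\begin{theorem}[Mixing by three-dimensional Navier--Stokes flows]\label{thm:NS}
The Lagrangian flow of every stationary Markov solution of \eqref{eq:NS} is exponentially mixing and chaotic.
\end{theorem}
\begin{proof}
See Section \ref{proof:NS}.
\end{proof}

\section{Examples}\label{sec:examples}

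\subsection{Shear flows on the torus}\label{sec:shears}

On $\T^d$ take the $2d(d-1)$ fields
\[
\sin(x_i)\,\partial_j,\qquad\cos(x_i)\,\partial_j,\qquad i\ne j .
\]
We check Assumption \ref{asm:bracket}. Fix a coordinate plane, and write $e_k=e^{\mathrm ik\cdot x}$ for $k\in\mathbb Z^2$. The complexified span of the four fields in this plane has the stream functions $e_{(\pm1,0)}$ and $e_{(0,\pm1)}$. Since $\{e_k,e_l\}=-(k\times l)e_{k+l}$, these generate every $e_k$ with $k\neq0$, and each such $e_k$ is a multiple of a bracket of two others. Thus $\mathfrak g'$ contains every field in that plane whose stream function is a trigonometric polynomial in its two coordinates.

Trigonometric polynomials realize arbitrary finite jets at finitely many points. If $x_i\ne y_i$, the planes $(i,j)$, $j\neq i$, give (i). The copies of $\mathfrak{sl}_2$ in the coordinate planes span $\mathfrak{sl}_d$, which gives (ii). In two dimensions, four fractional Brownian motions therefore suffice.

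\subsection{Eddy diffusivity of small-scale fractional noise}

Let the $\xi_k$ be as in Theorem \ref{thm:clt}, with $u=0$. For an integer $L\ge1$ and $\theta_0\in L^2_0$, let $\theta^L$ solve
\[
\rmd\theta^L+L^{2H-1}\sum_k\xi_k(Lx)\cdot\nabla\theta^L\,\rmd\bZ^k_t=0,\qquad\theta^L_0=\theta_0 .
\]

\begin{corollary}
For all $t,s>0$, we have $\E\|\theta^L_t-e^{t\,\mathsf D:\nabla^2}\theta_0\|^2_{H^{-s}}\to0$ as $L\to\infty$.
\end{corollary}
\begin{proof}
By self-similarity, the flow of this equation has the law of $x\mapsto x+\mathsf X^L_t(Lx)$. Let $\theta_0$ and $f$ be smooth. Freezing the slow variable in each periodicity cell gives
\[
\int\theta_0(x)f\big(x+\mathsf X^L_t(Lx)\big)\,\rmd\mu(x)=\iint\theta_0(x)f\big(x+\mathsf X^L_t(y)\big)\,\rmd\mu(x)\,\rmd\mu(y)+O(L^{-1}),
\]
uniformly in the noise. By Theorem \ref{thm:clt}, the right side tends to $\int f\,e^{t\mathsf D:\nabla^2}\theta_0\,\rmd\mu$ in $L^2(\Prob)$. Both evolutions are contractions of $L^2$, so the claim follows by density and the compactness of $L^2_0\subset H^{-s}$.
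\end{proof}

\section{Proof of main results}\label{sec:proofs}

\subsection{Proof of the spectral gap Theorem \ref{thm:gap}}\label{proof:gap}

\begin{proof}
For a unit vector $f$, let $T_f$ be the orthogonal projection onto $f$. Then
\[
\|\pi_2(\varphi)T_f-\pi_2(\psi)T_f\|_{\HS}\le2\|U_\varphi f-U_\psi f\|_{L^2}.
\]
So \eqref{eq:template} for $i=2$ implies it for $i=1$, with $\delta/2$ in place of $\delta$. It suffices to treat $i=2$ and $i=3$ separately.

Let $g_1=\id,g_2,\dots$ be $C^1$-dense in the admissible group $\Gamma$. Suppose that, for every $n$, \eqref{eq:template} fails for $F=\{g_1,\dots,g_n\}$ and $r=\delta=1/n$, with a unit vector $v_n$ and maps $\varphi_{n,g}$. Replace $v_n$ by $\pi_i(\varphi_{n,\id})v_n$ and $\varphi_{n,g}$ by $\varphi_{n,g}\circ\varphi_{n,\id}^{-1}$. Then, for each $g$ in the sequence,
\begin{equation}\label{eq:almostinv}
\varphi_{n,g}\to g\ \text{ in }C^1,\qquad\|\pi_i(\varphi_{n,g})v_n-v_n\|\to0 .
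\end{equation}

\textbf{The case $i=3$.} The probability measure with density $|v_n|^2$ differs from its image under $\hat\varphi_{n,g}$ by $o(1)$ in total variation. Moreover $\hat\varphi_{n,g}\to\hat g$ uniformly. Any weak limit of these measures is therefore invariant under each $\hat g_j$, and hence under $\Gamma$. This contradicts admissibility.

\textbf{The case $i=2$.} Extend $v_n$ by zero on the constants, and put $\rho_n=v_nv_n^*$. This is a non-negative operator on $L^2(M)$ of trace one. Write $U_{n,g}=U_{\varphi_{n,g}}$. By \eqref{eq:almostinv} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:trace}
\|U_{n,g}\rho_nU_{n,g}^*-\rho_n\|_{\rm tr}\le2\|\pi_2(\varphi_{n,g})v_n-v_n\|_{\HS}\to0 .
\end{equation}
Define a state on the bounded operators by $\varpi(P)=\lim\tr(\rho_nP)$, the limit being taken along a free ultrafilter.

Let $P$ be a classical pseudodifferential operator of order zero. Then so is $U_g^*PU_g$. Since $g^{-1}\circ\varphi_{n,g}\to\id$ in $C^1$, Lemma \ref{lem:commutator} gives $U_{n,g}^*PU_{n,g}\to U_g^*PU_g$ in operator norm. Together with \eqref{eq:trace}, this yields
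\begin{equation}\label{eq:state}
\varpi(U_g^*PU_g)=\varpi(P),\qquad g\in\{g_1,g_2,\dots\}.
\end{equation}

On compact operators, $\varpi=\tr(\rho\,\cdot\,)$ for a non-negative trace-class operator $\rho$, which vanishes on the constants. Smoothing operators are dense in the compact operators, so \eqref{eq:state} shows that $\rho$ commutes with each $U_{g_j}$. By strong continuity it commutes with $U_g$ for all $g\in\Gamma$. If $\rho\ne0$, the eigenspace of a positive eigenvalue is a finite-dimensional invariant subspace of $L^2_0$. Hence $\rho=0$.

Thus $\varpi$ vanishes on compact operators. By (P1) of Appendix \ref{app:pdo}, there is a probability measure $m$ on $S^*M$ with $\varpi(P)=\int\sigma_P\,\rmd m$, where $\sigma_P$ is the principal symbol. By (P2) and \eqref{eq:state}, $m$ is invariant under each $\hat g_j$, and hence under $\Gamma$. This again contradicts admissibility.
\end{proof}

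\subsection{Proof of the mixing criterion Theorem \ref{thm:criterion}}\label{proof:criterion}

\begin{proof}
\textbf{(i)} We work under the conditional law given $\cG$. Let $v$ be a unit vector, and let $\varphi,\psi$ be independent copies of $\varphi_n$. By unitarity,
\[
\|\E\,\pi_i(\varphi)v\|^2=1-\tfrac12\E\|\pi_i(\varphi)v-\pi_i(\psi)v\|^2 .
\]
For each $\psi\in\cO_r(\id)$ there is $g\in F$ such that $\|\pi_i(\varphi)v-\pi_i(\psi)v\|\ge\delta$ for \emph{all} $\varphi\in\cO_r(g)$. Otherwise we could choose maps $\varphi_g$ violating \eqref{eq:template}, with $\varphi_\id=\psi$. On $E_n$, the last expectation is therefore at least $\delta^2p^2$. This proves the bound on the norm.

For unit vectors $f,f'$ we have $|\langle U_{\eta_t}f,f'\rangle|^2=\langle\pi_2(\eta_t)T_f,T_{f'}\rangle_{\HS}$. By conditional independence, $\E[\pi_2(\eta_t)\mid\cG]$ is the product of the averages over the blocks, the last of which may be incomplete. Each factor is a contraction, and $N_{\lfloor t\rfloor}$ of them have norm at most $1-c$. This proves \eqref{eq:meansquare}.

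\textbf{(ii)} Fix $m>\frac d2+1$, and let $\alpha(t)=\|S_t\|_{H^m\to H^{-m}}\le1$. Let $(f_j)$ be an orthonormal basis of $L^2_0$ with $(1-\Delta)f_j=\lambda_jf_j$. Then $\sum\lambda_j^{-m}<\infty$ and
\[
\alpha(t)^2\le\sum_{j,k}\lambda_j^{-m}\lambda_k^{-m}|\langle S_tf_j,f_k\rangle|^2 .
\]
Put $\gamma_0=cq/2$ and $I=\int_0^\infty e^{\gamma_0t}\alpha(t)^2\,\rmd t$. Jensen's inequality, \eqref{eq:meansquare} and Assumption \ref{asm:env}(iii) give
\[
\E[I\mid\cG]\le C\int_0^\infty e^{\gamma_0t}(1-c)^{N_{\lfloor t\rfloor}}\,\rmd t<\infty\qquad\text{almost surely}.
\]
Hence $I$ is finite, with a tail controlled by $M$, $c$ and the law of $(N_n)$.

To obtain a bound at every time, note that
\[
|\langle(S_t-S_{t'})f,f'\rangle|\le\|f\|_{L^2}\|\nabla f'\|_{L^\infty}\,\E^B\|\dist(\eta_t,\eta_{t'})\|_{L^2(\mu)} .
\]
So $\alpha$ is $\beta$-H\"older on $[n,n+1]$ with constant $\Lambda(1+n)^2$, where $\Lambda=1+C\sum_j(1+j)^{-2}\E^BL_j$ is integrable. For $t\in[n,n+1]$, it follows that $\alpha\ge\alpha(t)/2$ on a subinterval of length $(\alpha(t)/(2\Lambda(1+n)^2))^{1/\beta}\le\frac12$. Therefore
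\[
\big(\alpha(t)/2\big)^{2+1/\beta}\le\big(\Lambda(1+n)^2\big)^{1/\beta}\,I\,e^{-\gamma_0n}.
\]
This is the claim for $s\geq m$. For $0<s<m$, interpolate with $\|S_t\|_{L^2\to L^2}\le1$.

\textbf{(iii)} The definition of $\pi_3$ extends to the pairs $(\varphi_n,A_{(n)})$, with $A_{(n)}$ in place of the derivative. The resulting operators are unitary and multiplicative, so the argument for (i) applies to them. Pairing with the constant function gives
\[
\E\Big[\int_{S^*M}|A_n(x)^{-T}\zeta|^{-d/2}\ \Big|\ \cG\Big]\le(1-c)^{N_n}.
\]
Consequently $\sum_ne^{\gamma_0n}|A_n(x)^{-T}\zeta|^{-d/2}<\infty$ almost surely, for a.e.\ $(x,\zeta)$. Since $|\det A_n|=1$, we have $|A_n^{-1}|\le|A_n|^{d-1}$. The claim follows with $\lambda=2\gamma_0/(d(d-1))$.
\end{proof}

We record that part (a) of Definition \ref{def:mixing} implies part (c). For $t\ge1$, the energy inequality \eqref{eq:energy} and (a) with $s=1$ give
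\begin{equation}\label{eq:atoc}
\|\theta_t\|_{L^2}^2\le\int_{t-1}^t\|\theta_{t'}\|_{H^{-1}}\|\theta_{t'}\|_{H^1}\,\rmd t'\le CD_\kappa\,\kappa^{-1/2}e^{-\gamma t}\|\theta_0\|_{H^1}^2 .
\end{equation}
For $t\le1$ the bound in (c) is trivial.

\subsection{Proof of the fractional mixing Theorem \ref{thm:fbm}}\label{proof:fbm}

\begin{proof}
We write the noise as an environment plus independent copies of finitely many closed loops. The facts (R1)--(R3) are stated in Appendix \ref{app:rough}. If $M$ is not a torus, omit $B$ throughout.

\textbf{Step 1: the loops.} Let $\Gamma$ be the set of time-one maps of $\dot x=\sum_k\xi_k(x)\dot h^k_t$, where $h\in C_c^\infty((0,1);\R^K)$. By Lemma \ref{lem:loops}, $\Gamma$ is an admissible group. Fix a template $F\subset\Gamma$, and for each $g\in F$ a loop $h_g$ that produces $g$. For $X\in\R^F$ write $X\cdot h=\sum_gX_gh_g$, and let $(\mathsf e_g)$ be the standard basis of $\R^F$.

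We use blocks of length $\tau$ and rescale them to length one. The drivers become $Y_t=Z_{\tau t}$ and $B_{\tau t}$, and the drift becomes $\tau u_{\tau t}$. By (R2) and (R3), there are $\varrho,\tau_0>0$ with the following property.
\begin{quote}
$(*)$ Let $\tau\le\tau_0$ and $\kappa\le1$. Let $\mathbf R$ be a geometric rough path on a block with $\|\mathbf R\|\le\varrho$, and let $|X-\mathsf e_g|\le\varrho$. Then the flow over that block, driven by the translate of $\mathbf R$ by $(X\cdot h,0)$, lies in $\cO_r(g)$.
\end{quote}
By (R2), choose $\varrho'>0$ such that translating a rough path of norm at most $\varrho'$ by $(-X\cdot h,0)$, with $|X|\le\varrho'$, gives a rough path of norm at most $\varrho$. By self-similarity, we can fix $\tau\le\tau_0$ so small that the lift of $(Y,B_{\tau\cdot})$ on a block has norm at most $\varrho'$ with probability at least $\frac34$.

\textbf{Step 2: the environment.} Take $Y$ to be two-sided, and put $h_{n,g}=h_g(\cdot-n)$. For $\phi\in C_c^\infty(\R;\R^K)$,
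\begin{equation}\label{eq:variance}
\Var\Big(\int\phi\cdot\rmd Y\Big)=c_H\tau^{2H}\|\phi\|^2_{\dot H^{1/2-H}} .
\end{equation}
Loops with different $n$ have disjoint supports, so
\[
\Big\|\sum_{n,g}a_{n,g}h_{n,g}\Big\|^2_{\dot H^{1/2+H}}\le\Big\|\sum_{n,g}a_{n,g}h_{n,g}\Big\|^2_{H^2}\le C\sum_{n,g}a_{n,g}^2 .
\]
By duality, $\sum_{n,g}(\int\phi\cdot\rmd h_{n,g})^2\le C\|\phi\|^2_{\dot H^{1/2-H}}$. For all small $\sigma>0$ we therefore have
\begin{equation}\label{eq:domination}
\mathcal Q(\phi):=\Var\Big(\int\phi\cdot\rmd Y\Big)-\sigma^2\sum_{n,g}\Big(\int\phi\cdot\rmd h_{n,g}\Big)^2\ge\frac12\Var\Big(\int\phi\cdot\rmd Y\Big).
\end{equation}
Let $Y^\circ$ be a centred Gaussian process with $\Var(\int\phi\cdot\rmd Y^\circ)=\mathcal Q(\phi)$. Let the $X_{n,g}$ be independent $N(0,\sigma^2)$ variables, independent of $Y^\circ$ and $B$, and write $X_n=(X_{n,g})_{g\in F}$. Decrease $\sigma$ so that $\Prob(|X_n|\le\varrho')\ge\frac34$. The process
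\begin{equation}\label{eq:split}
Y^\circ+\sum_{n,g}X_{n,g}h_{n,g}
\end{equation}
has the law of $Y$; in particular, $Y^\circ$ has a continuous version. The theorem concerns only this law, so we take \eqref{eq:split} as the definition of $Y$. Let $\cG=\sigma(Y^\circ)$.

On the $n$th block, let $\mathbf R_n$ be the translate of the lift of $(Y,B_{\tau\cdot})$ by $(-X_n\cdot h,0)$. By (R1) and (R2), $\mathbf R_n$ is the limit of the lifts of the piecewise linear approximations of $(Y^\circ,B_{\tau\cdot})$. It is thus a function of the increments of $Y^\circ$ and $B_{\tau\cdot}$ on that block. The $n$th block of the flow is a function of $\mathbf R_n$ and $X_n$. Hence the blocks are conditionally independent given $\cG$.

\textbf{Step 3: frequency of the template.} By the choices of $\varrho'$, $\tau$ and $\sigma$, we have $\Prob(\|\mathbf R_n\|\le\varrho)\ge\frac12$. So the event
\[
E_n=\big\{\Prob(\|\mathbf R_n\|\le\varrho\mid\cG)\ge\tfrac14\big\}
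\]
has probability $q\ge\frac13$. It depends only on the increments of $Y^\circ$ on the $n$th block, and not on $\kappa$. Since $X_n$ is independent of $(Y^\circ,B)$, property $(*)$ gives, on $E_n$,
\[
\Prob(\varphi_n\in\cO_r(g)\mid\cG)\ge p:=\tfrac14\min_{g\in F}\Prob(|X_0-\mathsf e_g|\le\varrho)>0 .
\]
By Lemma \ref{lem:decorrelation}, the blocks of increments of $Y^\circ$ form a stationary mixing sequence. Hence $N_n/n\to q$ almost surely. Assumption \ref{asm:env}(iv) follows from (R1) and (R3), uniformly in $\kappa$.

Theorem \ref{thm:criterion} now gives (a), and it gives (b) along the endpoints of the blocks. By (R1), (R3) and the Borel--Cantelli lemma, $\log|D\eta_t(x)|$ oscillates by $o(n)$ on the $n$th block. This gives (b) for all times. Part (c) follows from \eqref{eq:atoc}.
\end{proof}

\subsection{Proof of the loss of memory Theorem \ref{thm:clt}}\label{proof:clt}

\begin{proof}
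We use the construction of Section \ref{proof:fbm}, without $B$. The change of time by $\tau$ only multiplies $\mathsf D$ by a constant.

Call a diffeomorphism $\varphi$ \emph{balanced} if it has a lift $\tilde\varphi$ whose displacement $v_\varphi=\tilde\varphi-\id$ is periodic and has mean zero. This lift is unique, and $v_\varphi$ depends continuously on $\varphi$ in the uniform topology. The flow of a mean-zero divergence-free field is balanced, because the derivative of its mean displacement is the mean of the field. By smooth approximation, the maps $\varphi_n$ are balanced, as are the elements of $\Gamma$.

\textbf{Step 1: choice of the template.} We claim that the template can be chosen with the following additional property.
\begin{quote}
$(**)$ There do not exist a unit vector $e\in\R^d$, a function $\chi\in L^2_0$ and balanced maps $\varphi_g\in\cO_r(g)$ such that $\chi\circ\varphi_g+e\cdot v_{\varphi_g}$ is the same for all $g\in F$.
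\end{quote}
Suppose not. Fix a template $F_0$, enlarge it along a dense sequence in $\Gamma$, and let $r\to0$. We obtain sequences $e_n$, $\chi_n$ and $\varphi_{n,g}\to g$ violating $(**)$. For $f_n=\chi_n\circ\varphi_{n,\id}$ we have
\[
\|U_{\varphi_{n,g}}f_n-U_{\varphi_{n,\id}}f_n\|_{L^2}=\|\chi_n\circ\varphi_{n,\id}-\chi_n\circ\varphi_{n,g}\|_{L^2}=\|e_n\cdot(v_{\varphi_{n,g}}-v_{\varphi_{n,\id}})\|_{L^2}.
\]
The right side is bounded for $g\in F_0$. By \eqref{eq:template} with $i=1$, the sequence $\chi_n$ is bounded in $L^2$. Pass to a subsequence with $\chi_n\rightharpoonup\chi$ and $e_n\to e$. Since $U_{\varphi_{n,g}}\to U_g$ strongly, we get $\chi\circ g+e\cdot v_g=\chi$, first on the dense sequence and then for all $g\in\Gamma$.

Thus the function $e\cdot x+\chi(x)$ on $\R^d$ is invariant under the lifts of $\Gamma$. As in the proof of Lemma \ref{lem:loops}, it is annihilated by every field in $\mathfrak g'$, and so it is constant. This is impossible, since $\chi$ is periodic and $e\neq0$. We fix a template satisfying $(**)$.

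\textbf{Step 2: the corrector.} We follow Gordin's martingale method, conditionally on $\cG$. Let $\mathcal P_nf=\E[f\circ\varphi_n\mid\cG]$. This is the adjoint of $\E[\pi_1(\varphi_n)\mid\cG]$, so its norm on $L^2_0$ is at most $1-c\mathbf 1_{E_n}$. Put $\bar v_n=\E[v_{\varphi_n}\mid\cG]$, whose components lie in $L^2_0$, and define
\[
\chi_n=\sum_{j\ge n}\mathcal P_n\cdots\mathcal P_{j-1}\bar v_j .
\]
By H\"older's inequality and stationarity, the $j$th term has norm at most
\[
\big(\E(1-c)^{N_{j-n}}\big)^{1/4}\big(\E\|v_{\varphi_0}\|_{L^2}^4\big)^{1/4}
\]
in $L^2(\Prob\otimes\mu)$. By (R3) and Lemma \ref{lem:decorrelation}, these bounds are summable. So $(\chi_n)$ is a stationary, $\cG$-measurable sequence, and $\chi_n=\bar v_n+\mathcal P_n\chi_{n+1}$. Define
\[
m_n=v_{\varphi_n}+\chi_{n+1}\circ\varphi_n-\chi_n .
\]
Then $\E[m_n\mid\cG]=0$. Moreover $\int m_n\,\rmd\mu=0$ in every realization, and
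\begin{equation}\label{eq:telescope}
\tilde\eta_n(x)-x=\sum_{j<n}m_j(\eta_jx)+\chi_0(x)-\chi_n(\eta_nx).
\end{equation}

\textbf{Step 3: the limit for two parcels.} Let $x,y$ be independent uniform points, independent of the noise. The sequence $(m_j(\eta_jx),m_j(\eta_jy))$ is stationary and square integrable. It is a martingale difference sequence for the filtration $\sigma(\cG,x,y,X_0,\dots,X_{j-1})$.

It is also ergodic. The block shift $\vartheta$ on the noise $\omega=(Y^\circ,X)$ is mixing, and the sequence is generated by the skew product $(\omega,x,y)\mapsto(\vartheta\omega,\varphi_0x,\varphi_0y)$. The $n$-step correlation of two bounded product functions under this map has the form
\[
\E\Big[(G\circ\vartheta^n)\,G'\int(f_1\circ\eta_n)f_1'\,\rmd\mu\int(f_2\circ\eta_n)f_2'\,\rmd\mu\Big].
\]
For smooth $f_i,f_i'$, Theorem \ref{thm:fbm} shows that each inner integral converges almost surely to $\int f_i\,\rmd\mu\int f_i'\,\rmd\mu$. By dominated convergence and density, the skew product is mixing.

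The invariance principle for stationary ergodic martingale differences \cite{Bil} now applies. The limiting covariance has diagonal blocks $2\mathsf D:=\E\int m_0\otimes m_0\,\rmd\mu$. Its off-diagonal block is $\E[\int m_0\,\rmd\mu\otimes\int m_0\,\rmd\mu]=0$. The corrector terms in \eqref{eq:telescope} and the oscillations of $\tilde\eta_t(x)$ within blocks form stationary square-integrable sequences. Their maxima over $n$ blocks are therefore $o(\sqrt n)$ in probability.

Hence $(\mathsf X^L(x),\mathsf X^L(y))$ converges in law to a pair of independent copies of $\mathsf W$. The first two moments of $\int\Psi(\mathsf X^L(x))\,\rmd\mu(x)$ then converge to $\E\Psi(\mathsf W)$ and its square. This is the asserted convergence in $L^2(\Prob)$.

\textbf{Step 4: non-degeneracy.} Suppose that $e\cdot\mathsf De=0$ for a unit vector $e$. Then $e\cdot m_0=0$, that is,
\[
(e\cdot\chi_1)\circ\varphi_0+e\cdot v_{\varphi_0}=e\cdot\chi_0\qquad\text{almost surely}.
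\]
The functions $\chi_0$ and $\chi_1$ depend only on the environment. Fix a typical environment in $E_0$. The conditional law of $\varphi_0$ charges each $\cO_r(g)$, so the identity holds for some balanced map in each of these sets. This contradicts $(**)$.
\end{proof}

\subsection{Proof of the Navier--Stokes Theorem \ref{thm:NS}}\label{proof:NS}

\begin{proof}
Let $\cG=\sigma(u_n:n\in\mathbb N_0)$. By the Markov property, the paths $(u_t)_{t\in[n,n+1]}$ are conditionally independent given $\cG$, and the $n$th has a bridge law $\Prob^{u_n,u_{n+1}}$. The increments of $B$ on different blocks are independent. So the blocks of the flow, together with their linearizations, are conditionally independent. We shall show that, with positive probability, the bridge law charges a neighbourhood of every element of a template.

\textbf{Step 1: the template.} Let $\Gamma$ be the loop group of the shear fields in Section \ref{sec:shears}, and fix a template $F\subset\Gamma$. Each $g\in F$ is the time-one map of a smooth, mean-zero, divergence-free field $h_g(t,x)$ that vanishes near $t=0$ and $t=1$. For $\varrho>0$ put
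\[
O_g=\Big\{v\in C([0,1];V):\ \sup_t\|v_t-h_g(t)\|_V<\varrho\Big\}.
\]
Since $V\subset C^1$, we can fix $\varrho$ so small that the flow of $\rmd x=v_t(x)\,\rmd t+\sqrt{2\kappa}\,\rmd B_t$ over $[0,1]$ lies in $\cO_r(g)$ whenever $v\in O_g$, $\kappa\le1$ and $\sup_{t\le1}|B_t|\le\varrho$. For such $v$ the linearization is the derivative of the flow.

\textbf{Step 2: changing the path while keeping its endpoints.} By (S3), the stationary solution and the local strong solution with the same initial law assign the same probability to every Borel subset of $C([0,1];V)$. In this step and the next we therefore work with the strong solution $u$, which is a measurable function of $(u_0,W)$.

Since $H^{a-1}$ is an algebra, $b$ maps $V\times V$ boundedly into $H^{a-2}$. For small $\varrho'>0$ let
\[
\mathcal A=\Big\{u\text{ exists on }[0,1]\text{ and }\sup_{t\le1}\|u_t\|_V<\varrho'\Big\}.
\]
The stochastic convolution $z_t=\int_0^te^{\nu(t-t')\Delta}Q\,\rmd W_{t'}$ is a centred Gaussian element of $C([0,1];V)$, so it is as small as we like with positive probability. By (S2) and the energy estimate for $u-z$ in $V$, we have $\Prob(\mathcal A)>0$.

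Fix $g\in F$ and write $h=h_g$. Let $\varsigma$ be the minimum of $1$ and the first time at which $\|u_t\|_V\ge\varrho'$. On $[0,\varsigma]$ solve
\[
\partial_tw=\nu\Delta w-b(u+h,w)-b(w,u+h)-(1-t)^2b(w,w)-\frac{b(h,u)+b(u,h)}{(1-t)^2},\qquad w_0=0 .
\]
The last term is bounded because $h$ vanishes near $t=1$. The energy estimate in $V$ reads
\[
\frac{\rmd}{\rmd t}\|w\|_V^2+c_\nu\|w\|^2_{H^a}\le C\big(\|w\|_V^2+\|w\|_V^4+\|u\|_V^2\big),
\]
where $c_\nu>0$ and $C$ depends on $h$ and $\nu$. For small $\varrho'$, the adapted solution $w$ therefore exists on $[0,\varsigma]$ and satisfies
\begin{equation}\label{eq:w}
\sup_{t\le\varsigma}\|w_t\|_V+\|w\|_{L^2(0,\varsigma;H^a)}\le C\varrho' .
\end{equation}
Put $\tilde u=u+h+(1-t)^2w$. Expanding $b(\tilde u,\tilde u)$ gives
\[
\rmd\tilde u+b(\tilde u,\tilde u)\,\rmd t=\nu\Delta\tilde u\,\rmd t+Q\,\rmd W+f\,\rmd t,\qquad f=\partial_th-\nu\Delta h+b(h,h)-2(1-t)w .
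\]
Choose $\varrho'$ so that $(1+C)\varrho'<\varrho$ for every $g\in F$. On $\mathcal A$ we then have
\begin{equation}\label{eq:endpoints}
\tilde u\in O_g,\qquad\tilde u_0=u_0,\qquad\tilde u_1=u_1 .
\end{equation}

\textbf{Step 3: the modified path is typical.} By \eqref{eq:w}, $\int_0^\varsigma\|Q^{-1}f\|_{L^2}^2\,\rmd t$ is bounded by a constant. By Girsanov's theorem, there is an equivalent probability measure under which $u_0$ has the same law and
\[
\tilde W_t=W_t+\int_0^{t\wedge\varsigma}Q^{-1}f\,\rmd t'
\]
is a cylindrical Wiener process independent of $u_0$. On $\mathcal A$, the path $\tilde u$ is the strong solution associated with $(u_0,\tilde W)$. Hence, for every Borel set $\mathcal N\subset C([0,1];V)$,
\begin{equation}\label{eq:ac}
\Prob(u\in\mathcal N)=0\quad\Longrightarrow\quad\Prob(\mathcal A\cap\{\tilde u\in\mathcal N\})=0 .
\end{equation}
Take $\mathcal N=\{v\in O_g:\Prob^{v_0,v_1}(O_g)=0\}$. Conditioning the stationary solution on its endpoints shows that $\mathcal N$ is a null set. By \eqref{eq:endpoints} and \eqref{eq:ac}, we have $\Prob^{u_0,u_1}(O_g)>0$ almost surely on $\mathcal A$. The event $\mathcal A$ is the same for all $g\in F$. So there is $p_0>0$ for which the events
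\[
E_n=\Big\{\min_{g\in F}\Prob^{u_n,u_{n+1}}(O_g)\ge p_0\Big\}
\]
have probability $q>0$ for the stationary solution.

\textbf{Step 4: conclusion.} By Step 1, Assumption \ref{asm:env}(ii) holds with $p=p_0\,\Prob(\sup_{t\le1}|B_t|\le\varrho)$ for all $\kappa\le1$. Assumption \ref{asm:env}(iii) is the ergodic theorem. Assumption \ref{asm:env}(iv) holds with $\beta=\frac14$, because measure preservation gives
\[
\|\dist(\eta_t,\eta_{t'})\|_{L^2(\mu)}\le\int_{t'}^t\|u_s\|_{L^2}\,\rmd s+\sqrt2\,|B_t-B_{t'}|,\qquad t'\le t .
\]
Theorem \ref{thm:criterion} gives (a), and it gives (b) at integer times. On the $n$th block, $\log|A_t(x)|$ oscillates by at most $\int_n^{n+1}|\nabla u_t|(\eta_tx)\,\rmd t$. These variables are identically distributed and integrable under $\Prob\otimes\mu$, so they are $o(n)$ almost everywhere. This gives (b) for all times, and (c) follows from \eqref{eq:atoc}.
\end{proof}

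\appendix

\section{Notation and required background}\label{app:background}

\subsection{Geometric rough paths}\label{app:rough}

Fix $\frac14<\beta<\min(H,\frac12)$. We write $\|\mathbf R\|$ for the homogeneous $\beta$-H\"older norm of a geometric rough path on a unit interval. The following facts are in \cite[Chapters 9--12 and 15]{FV}; see also \cite{CHLN} for flows on manifolds.
\begin{enumerate}[(R1)]
\item An fBm, together with an independent Brownian motion, has a canonical geometric lift. It is the limit in probability of the lifts of the dyadic piecewise linear approximations, and its norm has Gaussian tails.
\item Translation of a geometric rough path by a Lipschitz path is jointly continuous. On lifts of piecewise smooth paths it is given by addition.
\item An equation such as \eqref{eq:flow}, with smooth divergence-free fields, generates a flow of smooth volume-preserving diffeomorphisms. The flow depends continuously in $C^1$ on the rough path and the drift, uniformly over bounded families of fields. On a unit interval, the $\beta$-H\"older constant of the trajectories is at most $C(1+\|\mathbf R\|^{1/\beta})$. The same bound holds for the logarithm of the Lipschitz constants of the flow and its inverse.
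\end{enumerate}

\subsection{Pseudodifferential operators}\label{app:pdo}

Let $\Psi^m$ denote the classical scalar pseudodifferential operators of order $m$ on $M$. The first two facts below are standard \cite{Hor}. The third is the commutator theorem of Calder\'on and Coifman--Meyer \cite{CM}.
\begin{enumerate}[(P1)]
\item The norm closure of $\Psi^0$ contains the compact operators on $L^2(M)$. The principal symbol identifies the quotient with the $C^*$-algebra $C(S^*M)$.
\item If $g$ is a smooth volume-preserving diffeomorphism and $P\in\Psi^0$, then $U_g^*PU_g\in\Psi^0$, with principal symbol $\sigma_P\circ\hat g$.
\item If $P\in\Psi^1$, then $\|[P,f]\|_{L^2\to L^2}\le C_P\|f\|_{C^1}$ for every smooth function $f$.
\end{enumerate}

\subsection{Advection and diffusion}\label{app:advection}

For the flows of Section \ref{sec:applications}, $\theta_t=\E^B[\theta_0\circ\eta_t^{-1}]$ solves the corresponding advection equation, with the diffusion term $\kappa\Delta\theta$. Its $L^2$ norm is non-increasing, and
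\begin{equation}\label{eq:energy}
\|\theta_t\|_{L^2}^2+2\kappa\int_0^t\|\nabla\theta_s\|_{L^2}^2\,\rmd s\le\|\theta_0\|_{L^2}^2 .
\end{equation}
These statements are classical for smooth velocities. They pass to the limit under smooth approximation of $Z$, by continuity of rough flows; see \cite{DFS}. For velocities in $L^2_{\rm loc}H^1$ they pass to the limit under mollification, by the stability theorem of \cite{DL}. In that case $\eta_t-\sqrt{2\kappa}B_t$ is the DiPerna--Lions flow of the field $u_t(\cdot+\sqrt{2\kappa}B_t)$.

\subsection{A Gaussian decoupling inequality}

Let $G_1,\dots,G_k$ be jointly Gaussian centred vectors. Suppose that
\[
\Var\Big(\sum_j\ell_j(G_j)\Big)\le2\sum_j\Var\ell_j(G_j)
\]
for all linear functionals $\ell_j$. Then, by \cite[Theorem 1]{CDP}, all bounded non-negative measurable functions $f_j$ satisfy
\begin{equation}\label{eq:CDP}
\E\prod_jf_j(G_j)\le\prod_j\big(\E f_j(G_j)^2\big)^{1/2}.
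\end{equation}
By martingale convergence, the $G_j$ may also be countable Gaussian families.

\section{Auxiliary results}\label{app:aux}

\subsection{Conjugation by maps close to the identity}

\begin{lemma}\label{lem:commutator}
Let $P\in\Psi^0$. Then $\|U_\psi^*PU_\psi-P\|_{L^2\to L^2}\to0$ as $\psi\to\id$ in the group of volume-preserving $C^1$ diffeomorphisms.
\end{lemma}
\begin{proof}
For a smooth function $f$ and a fixed smooth vector field $Y$,
\[
[P,fY]=[PY,f]-P\,(Yf)+f\,[P,Y].
\]
Here $PY\in\Psi^1$ and $[P,Y]\in\Psi^0$. Every vector field $v$ is a combination of finitely many fixed fields, with coefficients bounded in $C^1$ by $C\|v\|_{C^1}$. So (P3) gives
\[
\big\|[P,\,v\cdot\nabla+\tfrac12\dv v]\big\|_{L^2\to L^2}\le C_P\|v\|_{C^1}.
\]

First let $\psi(x)=\exp_xw(x)$ be smooth, with $\|w\|_{C^1}$ small; we do not assume that it preserves volume. The isotopy $\psi_s(x)=\exp_x(sw(x))$ is generated by fields $v_s$ with $\|v_s\|_{C^1}\le C\|w\|_{C^1}$. The unitary operators $\tilde U_sf=(|\det D\psi_s|^{-1/2}f)\circ\psi_s^{-1}$ satisfy
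\[
\partial_s\tilde U_s=-(v_s\cdot\nabla+\tfrac12\dv v_s)\tilde U_s .
\]
Differentiating $\tilde U_s^*P\tilde U_s$ on smooth functions gives $\|\tilde U_1^*P\tilde U_1-P\|\le C_P\|w\|_{C^1}$. For $w\in C^1$, approximate $w$ by smooth fields in $C^1$. The unitary operators converge strongly, so the bound persists. If $\psi$ preserves volume, then $\tilde U_1=U_\psi$.
\end{proof}

\subsection{The group generated by closed loops}

\begin{lemma}\label{lem:loops}
Let Assumption \ref{asm:bracket} hold. Then the time-one maps of $\dot x=\sum_k\xi_k(x)\dot h^k_t$, with $h\in C_c^\infty((0,1);\R^K)$, form an admissible group $\Gamma$.
\end{lemma}
\begin{proof}
Loops can be concatenated, reversed and reparametrized, so $\Gamma$ is a group. Let $Y$ be an iterated bracket of length $\ell\ge2$. The corresponding iterated commutator of the time-$s$ flows of the $\xi_k$ is driven by a closed loop. It gives a smooth curve $g_s\in\Gamma$ with $g_s=\id\pm s^\ell Y+O(s^{\ell+1})$. Consequently, a $\Gamma$-invariant function or measure on $M\times M$ or $S^*M$ is annihilated, as a distribution, by the Lie derivative along the field induced by any $Y\in\mathfrak g'$.

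Suppose that a finite-dimensional subspace of $L^2_0$ is invariant. The kernel of its orthogonal projection is an invariant function in $L^2(M\times M)$. By Assumption \ref{asm:bracket}(i), all its derivatives vanish off the diagonal. The complement of the diagonal is connected, since $d\ge2$, so the kernel is constant. It has mean zero, and hence it vanishes.

Suppose that $m$ is an invariant finite measure on $S^*M$. By Assumption \ref{asm:bracket}, the induced fields $\hat Y$, $Y\in\mathfrak g'$, span every tangent space of $S^*M$. The equations $\dv(m\hat Y)=0$ thus form an elliptic system, and $m$ has a smooth density $\rho$ with $\hat Y\rho+\rho\dv\hat Y=0$. Given $(x,\zeta)$, choose $Y\in\mathfrak g'$ with $Y(x)=0$ and $DY(x)^T\zeta=\zeta$. Then $\hat Y$ vanishes at $(x,\zeta)$, and the formula for $J_\varphi$ gives $\dv\hat Y(x,\zeta)=d$. Hence $\rho(x,\zeta)=0$. Since the point was arbitrary, $m=0$.
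\end{proof}

\subsection{Decorrelation of the environment}

The first estimate in the next proof is a form of the local independence of fBm \cite{NS}.

\begin{lemma}\label{lem:decorrelation}
In the setting of Section \ref{proof:fbm}, the blocks of increments of $Y^\circ$ form a stationary mixing sequence. Moreover, there are $C,c_1>0$ such that
\[
\E(1-c)^{N_n}\le C\exp\big(-c_1n^{(2-2H)/(3-2H)}\big).
\]
\end{lemma}
\begin{proof}
Stationarity follows from the invariance of $\mathcal Q$ under integer shifts. Let $\phi$ and $\phi'$ be test functions supported in $(0,1)$ and $(\ell,\ell+1)$, with $\ell\ge2$. Put $G=\int\phi\cdot\rmd Y^\circ$ and $G'=\int\phi'\cdot\rmd Y^\circ$. No loop $h_{n,g}$ meets both supports, so the covariance is that of $Y$:
\[
\E GG'=\tau^{2H}H(2H-1)\iint\phi(s)\cdot\phi'(t)\,|t-s|^{2H-2}\,\rmd s\,\rmd t .
\]
Multiply the kernel by smooth cut-offs that equal one on the two intervals and are supported within distance $\frac14$ of them. The product and all its derivatives are $O(\ell^{2H-2})$. Since $H-\frac12>-\frac12$, its norm in $\dot H^{H-1/2}\otimes\dot H^{H-1/2}$ is also $O(\ell^{2H-2})$. By duality, \eqref{eq:variance} and \eqref{eq:domination},
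\[
|\E GG'|\le C_0\,\ell^{2H-2}\|G\|_{L^2(\Prob)}\|G'\|_{L^2(\Prob)} .
\]
Variables of this form are dense in the Gaussian spaces of the two blocks. A stationary Gaussian sequence whose correlations tend to zero is mixing.

Now take the $k$ blocks with indices $0,\ell,\dots,(k-1)\ell$, where $k\ell\le n$ and $C_0k\ell^{2H-2}\le1$. They satisfy the hypothesis of \eqref{eq:CDP}. Since $\Prob(E_j)\ge\frac13$,
\[
\E(1-c)^{N_n}\le\E\prod_{j<k}(1-c\mathbf 1_{E_{j\ell}})\le(1-c/3)^{k/2}.
\]
For large $n$ we may take $\ell=\lceil n^{1/(3-2H)}\rceil$ and $k$ comparable to $n^{(2-2H)/(3-2H)}$.
\end{proof}

\end{document}
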